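# Form factor proof of the free-fermion scaling limit of the Lieb–Liniger gas and applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ground-state dynamics of the Lieb–Liniger gas, at any repulsive coupling, on length scales $\ell\to\infty$ and time scales $\ell^2$, where the linear Luttinger liquid description breaks down. We prove that, in the frame moving with the sound, all correlation functions of the density converge to those of a free chiral fermion with quadratic dispersion. The size $L$ of the system is arbitrary within $\ell\ll L\le e^{o(\ell)}$. For two-point functions we also take $L\to\infty$ first. This yields the rectangular line shape of the dynamical structure factor and the universal line shape of the spectral function predicted by Imambekov and Glazman.

## 1. Introduction

The Lieb–Liniger Hamiltonian
$$H=-\sum_{a=1}^N\partial_{x_a}^2+2c\sum_{a<b}\delta(x_a-x_b),\qquad c>0,\tag{1.1}$$
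describes $N$ bosons on a circle of length $L$. It is the basic example of an interacting quantum gas with exactly known eigenstates [2]. At $c=\infty$ the gas is equivalent to free fermions, and its correlation functions reduce to Fredholm determinants of sine type. At finite $c$ one has series instead. Kitanine, Kozlowski, Maillet, Slavnov and Terras [1] analysed the generalised sine kernel in order to extract the long-distance behaviour of such series term by term.

In 1981 Haldane [3] argued that the gas is a Luttinger liquid: its long-wavelength fluctuations are Gaussian and travel rigidly at the sound velocity. For a wave of size $\ell$ this picture fails at times of order $\ell^2$, and perturbation theory around it diverges. Twenty-five years later, Rozhkov [4] and Pereira et al. [5] proposed that the right variables on this time scale are free fermions with an effective mass, whatever the interaction. In 2009 Imambekov and Glazman [6] deduced a universal form of the spectral function, which was later related to the fourth Painlevé equation [8]. These predictions are the low-energy part of the theory of nonlinear Luttinger liquids [7].

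Their derivations rely on effective field theory. The form factor approach [9, 10, 11] starts from the microscopic model, but it requires unproved assumptions on the sums over intermediate states.

The purpose of this article is to prove these predictions for (1.1) at every $c>0$. Section 2 states the results:

- the convergence of all density correlation functions to those of free fermions;
- the small-momentum line shape of the dynamical structure factor in infinite volume;
- the small-momentum line shape of the spectral function in infinite volume.

Section 3 contains the estimates on Bethe roots. In Section 4 the form factors are split into a smooth part, whose limit we find, and a Cauchy determinant. Section 5 proves the free-fermion limit, and Section 6 treats the response functions. Two independent tools, a monotonicity property of the Bethe equations and a random growth of Young diagrams, are placed in the appendices.

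## 2. The problem and the main results

### 2.1 Assumptions and notations

We fix $c>0$ and a density $D>0$, and set $L=N/D$. Let $\theta(u)=2\arctan(u/c)$ and $K=\theta'$. Let $\hat K$ be the operator with kernel $K(u-u')/2\pi$ on $[-q,q]$. It preserves positivity and has norm less than one. Solutions of $(1-\hat K)f=g$ are extended off the interval by the equation itself. Put
$$Z=(1-\hat K)^{-1}1,\qquad v_g=\frac{(1-\hat K)^{-1}g'}{Z},$$
where $q$ is fixed by $\int_{-q}^qZ=2\pi D$. Write $v$ for $v_g$ with $g(u)=u^2$, and define
$$\mathcal Z=Z(q),\qquad v_s=v(q),\qquad \frac1{m_*}=\frac{v'(q)}{\mathcal Z}.$$
Thus $\mathcal Z^2$ is the Luttinger parameter, $v_s$ the sound velocity and $m_*$ the effective mass. Lemma 3.2 shows that $v_s$ and $m_*$ are positive and finite.

For $I_1<\dots<I_M$, the Bethe equations
$$L\mu_a+\sum_{b=1}^M\theta(\mu_a-\mu_b)=2\pi\Big(I_a-\frac{M+1}2\Big)\tag{2.1}$$
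have a unique real solution, and it is increasing [13]. For a set $\mathbb I=\{I_a\}$ of integers, let $|\mathbb I\rangle$ be the normalised symmetric function that is, on $x_1<\dots<x_M$, a positive multiple of
$$\prod_{a<b}\Big(1+\frac{\partial_{x_b}-\partial_{x_a}}c\Big)\det\big[e^{i\mu_jx_a}\big].\tag{2.2}$$
These vectors form an orthonormal eigenbasis of the $M$-particle Hamiltonian [14]. The energy is $E=\sum\mu_a^2$ and the momentum is $P=\sum\mu_a=\frac{2\pi}L\sum(I_a-a)$. The ground state has $I_a=a$ and energy $E_M$. For $M=N$ we denote it by $\Omega$.

The Bose fields are $\psi,\psi^\dagger$, and $\rho=\psi^\dagger\psi$. The letter $C$ denotes constants that depend only on $c$, $D$ and the test functions.

### 2.2 The main results

Let $\varphi\in C_c^\infty((\mathbb R\setminus\{0\})\times\mathbb R)$, and write $\varphi(\kappa,\omega)=\iint \check\varphi(y,s)e^{-i\kappa y+i\omega s}dy\,ds$. With $\tau=2m_*\ell^2$, the density seen from the moving frame is
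$$J_\ell(\varphi)=\ell\iint\check\varphi(y,s)\,\rho(\ell y+v_s\tau s,\ \tau s)\,dy\,ds .$$
Precisely, if $k$ and $\omega$ are the momentum and energy of $\mathbb I$ minus those of $\mathbb J$, then
$$\langle\mathbb I|J_\ell(\varphi)|\mathbb J\rangle=\ell\,\varphi\big(\ell k,\tau(\omega-v_sk)\big)\,\langle\mathbb I|\rho(0)|\mathbb J\rangle .\tag{2.3}$$
Let $T_\varphi$ be the operator on $L^2(\mathbb R)$ with kernel $\frac1{2\pi}\varphi(\kappa'-\kappa,\kappa'^2-\kappa^2)$. This kernel is smooth and compactly supported, so $T_\varphi$ is trace class. Let $\mathbf 1_-$ be the projection onto $\kappa<0$.

**Theorem 2.1.** *Let $\ell\to\infty$, $L/\ell\to\infty$ and $\log L=o(\ell)$. For all $n$ and $\varphi_1,\dots,\varphi_n$,*
$$\langle\Omega|J_\ell(\varphi_1)\cdots J_\ell(\varphi_n)|\Omega\rangle\longrightarrow\mathcal Z^n\,\partial_{t_1}\cdots\partial_{t_n}\det\Big[1+\mathbf 1_-\big(e^{t_1T_{\varphi_1}}\cdots e^{t_nT_{\varphi_n}}-1\big)\Big]\Big|_{t=0}.\tag{2.4}$$

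The right-hand side is $\mathcal Z^n$ times the density correlation function of free fermions with dispersion $\kappa^2$ and with all modes $\kappa<0$ filled. This limit is not Gaussian, since the smeared fermionic density is a bounded operator.

For two-point functions we remove the upper bound on $L$. Let $O_{-1}=\psi$, $O_0=\rho$ and $O_1=\psi^\dagger$. For $\chi\in C_c(\mathbb R)$ and $k>0$, rounded down to $2\pi\mathbb Z/L$, set
$$S^\epsilon_L(k;\chi)=L\sum_{|\mathbb I|=N+\epsilon,\ P=k}|\langle\mathbb I|O_\epsilon(0)|\Omega\rangle|^2\;\chi\Big(\frac{E-E_{N+\epsilon}-v_sk}{k^2/2m_*}\Big).$$
Up to a factor $2\pi$, this tests the dynamical structure factor when $\epsilon=0$, and the two parts of the spectral function when $\epsilon=\pm1$.

**Theorem 2.2.** *For every $\chi\in C_c(\mathbb R)$,*
$$\lim_{k\downarrow0}\ \limsup_{L\to\infty}\ \Big|\frac{2\pi}{\mathcal Z^2k}\,S^0_L(k;\chi)-\frac12\int_{-1}^1\chi(s)\,ds\Big|=0 .$$

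The line shape for the fields is described by Young diagrams. A box $\square$ has a content $\gamma$ (its column minus its row) and a hook length $h$. For a diagram $Y$ with $n$ boxes put
$$s_Y(z)=\prod_{\square\in Y}\frac{z+\gamma}{h},\qquad \mathsf M_z(Y)=\frac{n!\,s_Y(z)^2}{(z^2)_n},\qquad X(Y)=\frac2{n^2}\sum_{\square\in Y}\gamma\in[-1,1].$$
Here $(a)_n=a(a+1)\cdots(a+n-1)$. The weights $\mathsf M_z$ form a probability on diagrams of size $n$, the $z$-measure [20]. As $n\to\infty$, the law of $X$ under $\mathsf M_z$ converges to a probability $\nu_z$ (see Appendix B).

**Theorem 2.3.** *Let $\epsilon=\pm1$, $z=\epsilon/2\mathcal Z$ and $\alpha=z^2$. There is a constant $C_\epsilon\in(0,\infty)$ such that, for every $\chi\in C_c(\mathbb R)$,*
$$\lim_{k\downarrow0}\ \limsup_{L\to\infty}\ \Big|k^{1-3\alpha}S^\epsilon_L(k;\chi)-C_\epsilon\int\nu_z(dX)\int_0^\infty\chi(X+y)\,y^{\alpha-1}dy\Big|=0 .$$

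### 2.3 Comparison with known results

Theorem 2.2 says that the structure factor is asymptotically a rectangle of height $\mathcal Z^2m_*/k$ on $|\omega-v_sk|<k^2/2m_*$, as predicted in [4, 5, 7]. Since $v_s\mathcal Z^2=2\pi D$ [3], this rectangle exhausts the $f$-sum rule.

The numbers $s_Y(z)$ are the matrix elements of a chiral vertex operator between the Fermi sea and the excited states of free fermions. The limit in Theorem 2.3 is therefore the universal function of [6, 8]. For large argument it reduces to the power law of the linear theory.

The rigorous results known to us for interacting models, such as [25], concern the linear theory. Explicit dynamical results exist for impenetrable bosons [26] and for hard rods [24]. Power laws at the edges of the support for fixed momentum were derived non-rigorously in [12, 10]; they do not determine the line shapes above.

Several ideas below come from earlier work. The separation of a form factor into a smooth and a discrete part goes back to [15]. The weights $s_Y(z)^2$ enter the summation of form factors in [9]. The dominance of one particle–hole pair at small momentum or strong coupling is discussed in [22, 23], and the monotonicity of effective velocities in [21]. What we add is the control of the full sums over intermediate states.

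## 3. Estimates on the Bethe roots

### 3.1 Additivity

Write the left-hand side of (2.1) as $B(\mu)_a$. Its Jacobian is the Gaudin matrix $\mathcal G(\mu)$. This matrix is symmetric, has negative off-diagonal entries and has row sums $L$, and the same is true of its averages. Their inverses therefore have non-negative entries and row sums $1/L$. Hence
$$\|x-x'\|_p\le L^{-1}\|B(x)-B(x')\|_p,\qquad p=1,\infty .\tag{3.1}$$

From now on $|M-N|\le1$. Put $r=L^{-1}\sum|I_a-a|$. When $r$ is small, the relation $I_a-a=Y^+_{M+1-a}-Y^-_a$ defines a pair $Y=(Y^+,Y^-)$ of Young diagrams. We write $n_\pm=|Y^\pm|$ and $k_\pm=2\pi n_\pm/L$, so that $P=k_+-k_-$.

Adding a box of content $\gamma$ to $Y^+$ moves one quantum number from $M+\gamma$ to $M+\gamma+1$. Adding it to $Y^-$ moves one from $1-\gamma$ to $-\gamma$.

Define the counting function and the dressed momentum by
$$\eta(u)=\frac1{2\pi}\Big(Lu+\sum_a\theta(u-\mu_a)\Big)+\frac{M+1}2,\qquad p(u)=\int_{-q}^uZ,$$
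and put $u_\pm(\kappa)=p^{-1}(p(\pm q)\pm\kappa)$. Note that $\eta(\mu_a)=I_a$.

**Lemma 3.1.** *Let $r$ be small and $L$ large. The roots lie within $O(r+1/L)$ of $[-q,q]$, and $2\pi\eta=Lp+O(1)$ on compact subsets of $|\Im u|<c$. Uniformly for $g$ holomorphic and bounded by one on a fixed neighbourhood of $[-q,q]$,*
$$\sum_ag(\mu^Y_a)-\sum_ag(\mu_a^\emptyset)=\frac{2\pi}L\sum_\pm\pm\sum_{\square\in Y^\pm}v_g\big(u_\pm(2\pi\gamma/L)\big)+O(r/L).\tag{3.2}$$

*Proof —* We have $p(u)=u+\pi D+\frac1{2\pi}\int_{-q}^q\theta(u-u')Z(u')du'$. Let $x_a=p^{-1}(2\pi a/L)$. Comparing sums with integrals gives $B(x)_a=2\pi(a-\frac{M+1}2)+O(1)$. By (3.1), $\|\mu-x\|_\infty=O(r+1/L)$ and $\|\mu-x\|_1=O(1)$. Consequently
$$\sum_ag(\mu_a)=\frac L{2\pi}\int_{-q}^qgZ+O(1).$$
This gives the estimate on $\eta$, and so $\mu_a=p^{-1}(2\pi I_a/L)+O(1/L)$.

Apply $\mathcal G(\mu)$ to the vector $(v_g(\mu_a))_a$ and replace sums by integrals. The result is $L(1-\hat K)(Zv_g)(\mu_a)+O(1)=Lg'(\mu_a)+O(1)$. Therefore
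$$\frac{\partial}{\partial I_a}\sum_bg(\mu_b)=2\pi\big(\mathcal G^{-1}g'(\mu)\big)_a=\frac{2\pi}L\big(v_g(\mu_a)+O(1/L)\big).\tag{3.3}$$
All these estimates hold for real quantum numbers. We obtain (3.2) by integrating (3.3) while adding the boxes one at a time. ∎

The function $v$ is odd, so (3.2) with $g(u)=u^2$ gives
$$E-E_M=v_s(k_++k_-)+\frac{k_+^2X(Y^+)+k_-^2X(Y^-)}{2m_*}+O(r^3+r/L).\tag{3.4}$$
The next lemma, proved in Appendix A, shows that (3.4) covers all states of small energy and momentum.

**Lemma 3.2.** *We have $v'>0$ on $[-q,q]$. Every Bethe state satisfies $r\le C(E-E_M+|P|)$.*

### 3.2 The shift function

Consider a state $\mathbb J$ with $N$ roots $\lambda$ and counting function $\xi$, and a state $\mathbb I$ with $M=N+\epsilon$ roots $\mu$ and counting function $\eta$. We now label the roots by their quantum numbers, so that $\lambda_j=\xi^{-1}(j)$ for $j\in\mathbb J$ and $\mu_a=\eta^{-1}(a)$ for $a\in\mathbb I$. Put
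$$\varsigma(g)=\sum_ag(\mu_a)-\sum_jg(\lambda_j),\qquad F(u)=\xi(u)-\eta(u)=-\frac{\varsigma(\theta(u-\cdot))}{2\pi}-\frac\epsilon2 .\tag{3.5}$$
We use two asymptotic regimes, with $L\to\infty$ in both.

- **(F)** $\epsilon=\pm1$, the state $\mathbb J$ is the ground state, and $r\to0$ for $\mathbb I$.
- **(D)** $\epsilon=0$, the momentum transfer $k\ne0$ tends to $0$, and both states have $r=O(|k|)$ and $k_-=O(k^2)$.

Limits are taken along arbitrary sequences in these regimes, so they are uniform. Define
$$\Pi=(1-\hat K)^{-1}\frac{\theta(\cdot-q)+\pi}{2\pi},\qquad\varrho=(1-\hat K)^{-1}\frac{K(\cdot-q)}{2\pi}.$$
Both functions are positive, and $v_g(q)=\mathcal Z^{-1}\big(g'(q)+\int\varrho g'\big)$. The defining equation gives $\Pi(u)+\Pi(-u)=1$, so $0<\Pi<1$. The identity $\mathcal Z^{-1}=1+\Pi(-q)-\Pi(q)$ of Korepin and Slavnov [18] then yields
$$\Pi(-q)=1-\Pi(q)=1/2\mathcal Z .\tag{3.6}$$

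**Lemma 3.3.** *In regime (F), $F\to-\epsilon\Pi$ and $\varsigma(g)\to\epsilon g(q)-\epsilon\int_{-q}^q\Pi g'$. In regime (D), $\varsigma(g)=kv_g(q)$ and $F=k\varrho/\mathcal Z$, both up to $O(k^2+|k|/L)$. The statements on $F$ hold uniformly on a complex neighbourhood of $[-q,q]$.*

*Proof —* Regime (D) follows from (3.2) and (3.5).

In regime (F), (3.2) allows us to assume $Y=\emptyset$. By Lemma 3.1 the functions $F$ form a normal family. Let $F_\infty$ be a limit point. Since $\mu_a-\lambda_a=2\pi F(\mu_a)/LZ(\mu_a)+O(L^{-2})$, we get $\varsigma(g)\to\int F_\infty g'+\epsilon g(q)$. Inserting this in (3.5) gives $F_\infty=-\epsilon\Pi$. ∎

## 4. The form factors

### 4.1 The determinant representation

Let $Q(u)=\prod_j(u-\lambda_j)/\prod_a(u-\mu_a)$, let $Q_a$ be its residue at $\mu_a$, and put $W(u)=i\big(Q(u+ic)-Q(u-ic)\big)$. Partial fractions give
$$W(u)=\sum_bK(u-\mu_b)Q_b-2c\,\delta_{\epsilon,-1}.\tag{4.1}$$
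Hence the constant vector is an eigenvector of the matrix $\mathcal M_{ab}=W(\mu_a)\delta_{ab}-K(\mu_a-\mu_b)Q_b$. Let $T$ be the determinant of the map induced by $\mathcal M$ on $\mathbb C^M$ modulo constants.

We use the following known formula, valid when no $\mu_a$ equals a $\lambda_j$:
$$|\langle\mathbb I|O_\epsilon(0)|\mathbb J\rangle|^2=\frac{\kappa_\epsilon^2\,T^2\,\mathcal C^2}{\det\mathcal G(\lambda)\det\mathcal G(\mu)}\ \frac{\prod_{a<b}\big((\mu_a-\mu_b)^2+c^2\big)}{\prod_{i<j}\big((\lambda_i-\lambda_j)^2+c^2\big)} .\tag{4.2}$$
Here $\kappa_{-1}=2c$, $\kappa_0=k\neq0$, $\kappa_1=1$, and
$$\mathcal C^2=\frac{\prod_{a<b}(\mu_a-\mu_b)^2\prod_{i<j}(\lambda_i-\lambda_j)^2}{\prod_{a,j}(\mu_a-\lambda_j)^2}.$$
For $\epsilon=1$ this is equation (41) of [16], whose matrix $U$ is minus the transpose of the induced map. For $\epsilon=-1$ it is the formula of [17], written there in terms of $\det\mathcal M=-2cT$. For $\epsilon=0$ it is Slavnov's formula [15], usually written in the form (4.3) below. In each case we have divided by the Gaudin–Korepin norms. The continuum limit underlying these formulae is justified in [17].

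Adding $K(q-\mu_b)Q_b$ to $\mathcal M_{ab}$ leaves the induced map unchanged, and turns the eigenvalue on constants into $W(q)$. Thus
$$T=\frac{\mathcal D}{W(q)}\prod_aW(\mu_a),\qquad\mathcal D=\det\Big[\delta_{ab}-\big(K(\mu_a-\mu_b)-K(q-\mu_b)\big)\frac{Q_b}{W(\mu_b)}\Big].\tag{4.3}$$
Computing the argument of $Q(u+ic)$ for real $u$ gives
$$W=2(-1)^\epsilon V\sin\pi F,\qquad V(u)=\exp\Big\{-\tfrac12\varsigma\big(\log((u-\cdot)^2+c^2)\big)\Big\}.\tag{4.4}$$
In both regimes $F$ takes no integer value near $[-q,q]$, so the roots do not coincide.

Put $f(a)=F(\eta^{-1}(a))$ and $t_a=a+f(a)$, so that $t_a=\xi(\mu_a)$. Square brackets will denote divided differences. Insert (4.3) and (4.4) in (4.2), and write each difference of roots in $\mathcal C$ as $u-u'=(\xi(u)-\xi(u'))/\xi[u,u']$. This gives
$$|\langle\mathbb I|O_\epsilon(0)|\mathbb J\rangle|^2=\mathcal A\,L^{-\epsilon^2}\Delta,\qquad\Delta=\frac{\prod_{a<b}(t_a-t_b)^2\prod_{i<j}(i-j)^2}{\prod_{a,j}(t_a-j)^2}\prod_a\frac{\sin^2\pi f(a)}{\pi^2},\tag{4.5}$$
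with $a,b\in\mathbb I$ and $i,j\in\mathbb J$. The smooth part is
$$\mathcal A=\Big(\frac{2\pi}c\Big)^\epsilon\Big(\frac{\kappa_\epsilon\mathcal D}{W(q)}\Big)^2\ \frac{e^{-\varsigma\otimes\varsigma(\mathcal L)}}{\mathcal N_\lambda\mathcal N_\mu}\prod_a\frac{\xi'(\mu_a)}{\eta'(\mu_a)},$$
where
$$\mathcal L(u,u')=\log\frac{|u-u'+ic|\,\xi[u,u']}L,\qquad\mathcal N_\mu=\frac{\det\mathcal G(\mu)}{\prod_a2\pi\eta'(\mu_a)},$$
and $\mathcal N_\lambda$ is defined in the same way.

### 4.2 The limit of the smooth part

**Proposition 4.1.** *In regime (F), $\mathcal A$ has a finite positive limit. In regime (D), $\mathcal D\to\mathcal Z\det(1-\hat K)>0$ and*
$$\mathcal A=\Big(\frac{\mathcal Zk}{2\pi F(q)}\Big)^2(1+o(1)).$$

*Proof —* Convergence of Riemann sums and Hadamard's bound give $\mathcal N_\lambda,\mathcal N_\mu\to\det(1-\hat K)>0$. By Lemma 3.3 the exponential factor and the product over $a$ have positive limits, both equal to $1$ in regime (D). It remains to treat $\mathcal D$.

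Choose a loop $\mathscr C$ around $[-q,q]$ in $|\Im u|<c/2$, so thin that $\sin\pi\Pi$ and $\varrho$ have no zeros on or inside it. By (4.4), $W$ eventually has none either. Then
$$\Lambda(g):=\sum_b\frac{Q_b\,g(\mu_b)}{W(\mu_b)}=\oint_{\mathscr C}\frac{Q\,g}{W}\frac{du}{2\pi i}.$$
So $\mathcal D$ is the Fredholm determinant of $K(u-u')-K(q-u')$ with respect to $\Lambda$, realised on the fixed contour $\mathscr C$. It converges as soon as the density on $\mathscr C$ does. Recall that $Q(u)=\exp\{-\varsigma(\log(u-\cdot))\}$.

*Regime (D).* We may replace $Q$ by $Q-1$ in the integral. Lemma 3.3 gives
$$Q(u)-1=\frac k{\mathcal Z}\Big(\frac1{u-q}+\int_{-q}^q\frac{\varrho(u')du'}{u-u'}\Big)+o(k),\qquad W=\frac{2\pi k}{\mathcal Z}\varrho+o(k).$$
Hence $\Lambda$ tends to $du/2\pi$ on $[-q,q]$ plus an atom at $q$. The atom does not contribute, because the kernel vanishes at $u=q$. What remains is a rank-one perturbation of $1-\hat K$, whose determinant is
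$$\det(1-\hat K)\,\big(1+(\hat KZ)(q)\big)=\mathcal Z\det(1-\hat K).$$

*Regime (F).* Now
$$Q(u)\to(u-q)^{-\epsilon}\exp\Big\{-\epsilon\int_{-q}^q\frac{\Pi(u')du'}{u-u'}\Big\},\qquad\epsilon W\to W_+:=2V\sin\pi\Pi>0 .$$
The singularities at $\pm q$ are integrable because $0<\Pi<1$, so we can collapse $\mathscr C$ onto the interval. The jump of $Q$ contains a factor $\sin\pi\Pi$ which cancels the one in $W$. The limit of $\Lambda$ is thus a finite measure with positive density.

Let $K_\Lambda$ be the operator with kernel $K(u-u')$ with respect to this measure. By (4.1), $W_+-K_\Lambda W_+=b$ is a non-negative constant.

Suppose that the limit of $\mathcal D$ vanishes. Then there is a real continuous $g\neq0$ with $g(q)=0$ such that $g-K_\Lambda g$ is constant. Writing $g=W_+\hat g$, we find that
$$b\,\hat g(u)+\int K(u-u')W_+(u')\big(\hat g(u)-\hat g(u')\big)\Lambda(du')$$
is constant. Comparing its values at a maximum and at a minimum of $\hat g$ shows that $\hat g$ is constant. Since $g(q)=0$, this forces $g=0$, a contradiction. ∎

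## 5. The free-fermion limit

In this section $M=N$, and $\ell,L$ are as in Theorem 2.1. We identify $|\mathbb I\rangle$ with the wedge product of the elements of $\mathbb I$ in increasing order. This defines fermion operators $\mathsf c_a^\dagger\mathsf c_j$. Let $d(\mathbb I)$ be the number of elements of $\mathbb I$ outside $\{1,\dots,N\}$.

Call a state *admissible* if $r\le C/\ell$ and $k_-\le C/\ell^2$. By (2.3), a fixed number of operators $J_\ell(\varphi)$ applied to $\Omega$ only produce states with $P=O(1/\ell)$ and $E-E_N-v_sP=O(\ell^{-2})$. These are admissible by Lemma 3.2 and (3.4). Since $\varphi$ vanishes near $\kappa=0$, every non-zero matrix element between them is in regime (D), with $|k|\asymp1/\ell$.

### 5.1 The matrix elements of the density

**Proposition 5.1.** *Let $\mathbb I,\mathbb J$ be admissible with $|k|\asymp1/\ell$, and let $|\mathbb I\setminus\mathbb J|=n+1$. Then*
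$$|\langle\mathbb I|\rho(0)|\mathbb J\rangle|\le\Big(\frac C\ell\Big)^{n+1}\sum_\sigma\ \prod_{j\in\mathbb J\setminus\mathbb I}\frac1{|\sigma(j)-j|},\tag{5.1}$$
*where $\sigma$ runs over the bijections $\mathbb J\setminus\mathbb I\to\mathbb I\setminus\mathbb J$. If $\mathbb I$ is obtained from $\mathbb J$ by a single hop $j\to a$, then*
$$\langle\mathbb I|\rho(0)|\mathbb J\rangle=\frac{\mathcal Z}L\,\langle\mathbb I|\mathsf c_a^\dagger\mathsf c_j|\mathbb J\rangle\,\big(1+(1+d(\mathbb J))\,o(1)\big).\tag{5.2}$$

*Proof — Step 1: the modulus.* By Cauchy's formula, $\Delta=(\det S_{\mathbb I\mathbb J})^2$ with
$$S_{aj}=\frac{\sin\pi f(a)}{\pi(t_a-j)}.$$
Lemma 3.3 gives $f=O(1/\ell)$ and $f[a,b]=O(1/\ell L)$. Let $\mathbb K=\mathbb I\cap\mathbb J$. Up to the sign of the reordering, Cauchy's formula also gives
$$\det S_{\mathbb I\mathbb J}=\det S_{\mathbb K\mathbb K}\ \det S_{\mathbb I\setminus\mathbb J,\,\mathbb J\setminus\mathbb I}\prod_{b\in\mathbb K}\Big(\prod_{a\in\mathbb I\setminus\mathbb J}\frac{t_a-t_b}{t_a-b}\prod_{j\in\mathbb J\setminus\mathbb I}\frac{j-b}{j-t_b}\Big).\tag{5.3}$$
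The last product is positive and equals $\exp O((n+1)\log L/\ell)$.

For the first factor, write $\delta=a-b$. Then
$$\det S_{\mathbb K\mathbb K}=\prod_{a\in\mathbb K}\frac{\sin\pi f(a)}{\pi f(a)}\prod_{a<b\in\mathbb K}\frac{1+f[a,b]}{(1+f(a)/\delta)(1-f(b)/\delta)}.$$
The logarithm of the $(a,b)$ factor is
$$-\tfrac12\log\Big(1-\frac{f(a)^2}{\delta^2}\Big)-\tfrac12\log\Big(1-\frac{f(b)^2}{\delta^2}\Big)+O\Big(\frac1{\ell^2L^2}+\frac1{\ell^3L\delta^2}\Big).$$
Euler's product for the sine now gives
$$\log\det S_{\mathbb K\mathbb K}=\frac12\sum_{a\in\mathbb K}\ \sum_{b\in\mathbb Z\setminus\mathbb K}\log\Big(1-\frac{f(a)^2}{(a-b)^2}\Big)+O(\ell^{-2}).$$
The double sum is negative, so $0<\det S_{\mathbb K\mathbb K}\le2$. For a single hop the double sum is $O(\ell^{-2}(\log L+d(\mathbb J)))$.

Expanding the second determinant in (5.3), and using $\mathcal A=O(1)$, proves (5.1). A single hop must take place near the right Fermi point, since $k_-=O(\ell^{-2})$. Hence $f(a)/F(q)\to1$. As $a-j=kL/2\pi$, Proposition 4.1 gives (5.2) in modulus.

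*Step 2: the sign.* Fix $L$, $\mathbb I$ and $\mathbb J$, with the two states differing by one hop, and let $c$ vary in $(0,\infty)$. Reflection $x\mapsto L-x$ followed by complex conjugation multiplies every function (2.2) by the same sign. It also preserves $\rho(0)$. So $m(c)=\langle\mathbb I|\rho(0)|\mathbb J\rangle$ is real, and it is analytic in $c$.

By (4.2), $m^2=\tilde m^2$, where $\tilde m$ is $kT\det[(\mu_b-\lambda_i)^{-1}]$ times a positive analytic function. Hence $m=\pm\tilde m$ with a sign independent of $c$.

Let $c\to\infty$. The functions (2.2) become Slater determinants, so $m\to L^{-1}\langle\mathbb I|\mathsf c_a^\dagger\mathsf c_j|\mathbb J\rangle$. The Bethe equations give $\mu_b-\lambda_b\sim2k/cL$ for $b\in\mathbb K$. Therefore
$$\det[(\mu_b-\lambda_i)^{-1}]\sim\langle\mathbb I|\mathsf c_a^\dagger\mathsf c_j|\mathbb J\rangle\,k^{-1}(cL/2k)^{N-1}.$$
Since $K=2/c+O(c^{-3})$ and $\sum_bQ_b=k$, we also have $T\sim(2k/c)^{N-1}$. Thus $m=\tilde m$.

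Return to the given $c$. By (4.3) and (4.4), $\tilde m$ has the sign of $k\,\mathcal D\det S_{\mathbb I\mathbb J}/W(q)$. The numbers $k$, $W(q)$, $f(a)$ and $a-j$ have the same sign, and $\mathcal D>0$. By (5.3), the sign of $m$ is that of the reordering, namely $\langle\mathbb I|\mathsf c_a^\dagger\mathsf c_j|\mathbb J\rangle$. ∎

### 5.2 Proof of Theorem 2.1

Put $\kappa_a=2\pi\ell(a-N-\frac12)/L$ and
$$\mathsf j(\varphi)=\frac\ell L\sum_{a,j}\varphi(\kappa_a-\kappa_j,\kappa_a^2-\kappa_j^2)\,\mathsf c_a^\dagger\mathsf c_j .$$
This operator maps admissible states to admissible states, with a larger constant. For a hop $j\to a$ near the right Fermi point, (3.4) gives $\tau(\omega-v_sk)=\kappa_a^2-\kappa_j^2+O(1/\ell+\ell/L)$.

Consider the $N$-element sets that agree with $\{1,\dots,N\}$ outside two windows of width $CL/\ell$ around $1$ and $N$. They include the admissible states. On these sets define two matrices $\mathbf A,\mathbf B$, supported on single hops $j\to a$, with entries $1/|a-j|$ and $\ell/L$ respectively.

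In each term of (5.1), the longest hop has length at least $L/(C\ell(n+1))$. The other $n$ hops can be performed in $n!$ orders. So Proposition 5.1 gives the following entrywise bounds on admissible columns:
$$|\mathsf j|\le C\mathbf B,\qquad|J_\ell-\mathcal Z\mathsf j|\le o(1)\,\mathbf B\,(1+d)+C\sum_{n\ge1}\frac{n+1}{n!}\Big(\frac C\ell\Big)^n\mathbf B\mathbf A^n .\tag{5.4}$$

A hop changes $d$ by at most one. On the subspace with a given value of $d$,
$$\|\mathbf A\|\le C(d+1)\log L,\qquad\|\mathbf B\|\le C(d+1).\tag{5.5}$$
To see this, split the hops according to their effect on $d$.

- A hop that preserves $d$ moves one of the $d$ particles or $d$ holes. The row and column sums are at most $Cd\log L$ for $\mathbf A$ and $Cd$ for $\mathbf B$, so Schur's test applies.
- For hops that increase $d$, each final state has at most $(d+1)^2$ preimages. The squared entries of a column sum to at most $C\log L$ for $\mathbf A$ and $C$ for $\mathbf B$, so the Cauchy–Schwarz inequality applies.
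- Hops that decrease $d$ give the adjoint of the previous case.

Let $\Xi_d$ be the component of a vector $\Xi$ in the subspace $d$, and put $\|\Xi\|_s=\sum_de^{sd}\|\Xi_d\|$. By (5.5),
$$\frac1{n!}\|\mathbf B\mathbf A^n\Xi_d\|_s\le(Ce^s)^{n+1}(\log L)^n\,\frac{(d+n+1)!}{d!\,n!}\,e^{sd}\|\Xi_d\| .$$
The quotient of factorials is at most $4^{d+n}$, and $\log L=o(\ell)$. Hence, for fixed $s\ge0$ and $\Xi$ supported on admissible states, (5.4) gives
$$\|(J_\ell-\mathcal Z\mathsf j)\Xi\|_s\le o(1)\|\Xi\|_{s+2},\qquad\|\mathsf j\,\Xi\|_s\le C_s\|\Xi\|_{s+2}.$$
Induction on the number of factors yields, for every $s$,
$$\big\|J_\ell(\varphi_1)\cdots J_\ell(\varphi_n)\Omega-\mathcal Z^n\mathsf j(\varphi_1)\cdots\mathsf j(\varphi_n)\Omega\big\|_s\to0 .\tag{5.6}$$

The expectation of $e^{t_1\mathsf j(\varphi_1)}\cdots e^{t_n\mathsf j(\varphi_n)}$ in a Slater determinant is a determinant of one-particle operators. Here it is the determinant in (2.4), discretised with mesh $2\pi\ell/L\to0$. Its Taylor coefficients are polynomials in Riemann sums of piecewise continuous, compactly supported functions, so they converge. ∎

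Formula (5.6) says more than the theorem: the limiting fermions are the Bethe quantum numbers themselves.

## 6. Applications to the response functions

When $L\to\infty$ first, the number of particle–hole pairs that contribute diverges, and the bounds of Section 5 no longer suffice. For two-point functions we use the positivity of the terms instead. In this section $\mathbb J$ is the ground state, and $k>0$.

### 6.1 Form factors from the ground state

By (3.2) and (3.5), the numbers $\epsilon+F(q)$ and $-F(-q)$ equal $z_+(Y)$ and $z_-(Y)$ up to $O(r/L)$, where
$$z_\sigma(Y)=z_\sigma^\emptyset+\frac1L\sum_{\sigma'=\pm}\ \sum_{\square\in Y^{\sigma'}}U_{\sigma\sigma'}(\gamma/L).\tag{6.1}$$
The functions $U_{\sigma\sigma'}$ are holomorphic near $0$, real on the real axis and independent of $L$. In regime (F), $z_\pm\to\epsilon/2\mathcal Z$ by (3.6). In regime (D), $z^\emptyset_\pm=0$ and $z_\pm=\pm k\varrho(\pm q)/\mathcal Z+O(k^2+k/L)$.

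Put $\vartheta=1$ in regime (F) and $\vartheta=k$ in regime (D). Then $|z_\pm|<1$ and $\operatorname{dist}(z_\pm,\mathbb Z)\ge\vartheta/C$. For a diagram with $n$ boxes set
$$\mathcal H=\frac1n\sum_\square\log\frac n{1+|\gamma|},$$
with $\mathcal H=0$ if $n=0$.

**Proposition 6.1.** *In both regimes,*
$$|\langle\mathbb I|O_\epsilon(0)|\Omega\rangle|^2=\mathcal A'\prod_\pm L^{-z_\pm^2}\,s_{Y^\pm}(z_\pm)^2\;e^{O(r\mathcal H(Y^\pm))}.\tag{6.2}$$
*In regime (F), $\mathcal A'$ has a finite positive limit $A_\epsilon$. In regime (D), $\mathcal A'=(\mathcal Zk/2\pi z_+)^2(1+o(1))$.*

*Proof —* We have $\prod_{j=1}^N(t-j)=\pm\Gamma(t)\Gamma(N+1-t)\sin(\pi t)/\pi$. With $G$ the Barnes function, (4.5) becomes
$$\Delta=G(N+1)^2\prod_{a<b}(a-b)^2\prod_{a\ne b}(1+f[a,b])\prod_a\big(\Gamma(t_a)\Gamma(N+1-t_a)\big)^{-2}.\tag{6.3}$$
We keep the function $f$ fixed and regard (6.3) as a function of the set $\mathbb I$. Let $\Psi=\Gamma'/\Gamma$.

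*Step 1: adding the boxes.* Each box changes the product of the $1+f[a,b]$ by a factor $e^{O(1/L)}$.

By the hook-content formula, the Vandermonde determinant of $\mathbb I$ is that of $\{1,\dots,M\}$ times $\prod_\pm\prod_{\square\in Y^\pm}(M+\gamma)/h$. This holds up to a factor $e^{O(r^2)}$, which comes from the pairs of displaced points at opposite ends.

A box of content $\gamma$ in $Y^+$ replaces $t=t_{M+\gamma}$ by $t+1+\delta$, with $\delta=O(\vartheta/L)$. It multiplies $1/\Gamma(t)\Gamma(N+1-t)$ by
$$\frac{N-t}t\cdot\frac{\Gamma(t+1)}{\Gamma(t+1+\delta)}\cdot\frac{\Gamma(N-t)}{\Gamma(N-t-\delta)}.$$
Here $t-N=\gamma+z_++O(\vartheta(1+|\gamma|)/L)=(\gamma+z_+)e^{O(1/L)}$, and $t=(M+\gamma)e^{O(1/L)}$. Moreover $\Psi(t+1)=\log L+O(1)$ and, by the reflection formula, $\Psi(N-t)=\log(1+|\gamma|)+O(1/\vartheta)$. So the modulus of the multiplier is
$$\frac{|z_++\gamma|}{M+\gamma}\exp O\Big(\frac1L\log\frac L{1+|\gamma|}\Big).$$
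The left end is symmetric. Taking the product over all boxes,
$$\frac{\Delta(\mathbb I)}{\Delta(\{1,\dots,M\})}=e^{O(r\log(1/r))}\prod_\pm s_{Y^\pm}(z_\pm)^2e^{O(r\mathcal H(Y^\pm))}.$$

*Step 2: the full interval.* Put $a^*=M+1-a$, $\tilde f=\epsilon+f$ and
$$e(a,y)=\log\frac{\Gamma(a+y)}{\Gamma(a)}-y\Psi(a)-\frac{y^2}{2a}=O(y^2/a^2).$$
The last estimate applies because $|f|$ and $|\tilde f|$ stay below a constant less than one. We have the exact identity $\sum_{a\ne b}f[a,b]=2\sum_af(a)(\Psi(a)-\Psi(a^*))$. It cancels the terms linear in $f$ in (6.3), and leaves
$$\begin{aligned}\log\Delta(\{1,\dots,M\})={}&\Big[2\log\frac{G(N+1)}{G(M+1)}+2\epsilon\sum_a\Psi(a)\Big]+\sum_{a\ne b}\big(\log(1+f[a,b])-f[a,b]\big)\\&-\sum_a\Big(\frac{f(a)^2}a+\frac{\tilde f(a)^2}{a^*}\Big)-2\sum_a\big(e(a,f(a))+e(a^*,-\tilde f(a))\big).\end{aligned}$$
By Stirling's formula the bracket is $\epsilon^2\log L+\mathrm{const}+o(1)$, and it is zero for $\epsilon=0$. The function $x\mapsto f(Lx)$ converges on a complex neighbourhood of $[0,D]$. The second term therefore converges as a Riemann sum, and the fourth by dominated convergence. The third is $-(z_+^2+z_-^2)\log L$ plus a convergent quantity.

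In regime (D) all these convergent quantities are $O(k^2)$. Combining the two steps with (4.5) and Proposition 4.1 gives (6.2). ∎

### 6.2 Summation over the diagrams

The exponents $z_\pm$ in (6.2) depend on $Y$. Although this dependence is weak, it cannot be neglected term by term, because the error would be multiplied by powers of $\log L$. The following result, proved in Appendix B, shows that it disappears in the sum.

**Proposition 6.2.** *Fix the sizes $n_\pm$ along a sequence in regime (F) or (D), with $n_+\to\infty$. Let $|\beta(Y)|\le Cr(\mathcal H(Y^+)+\mathcal H(Y^-))$. Then, uniformly for $\chi$ in a bounded set of Lipschitz functions on $[-1,1]$,*
$$\sum_{|Y^\pm|=n_\pm}\mathsf M_{z_+(Y)}(Y^+)\,\mathsf M_{z_-(Y)}(Y^-)\,e^{\beta(Y)}\chi(X(Y^+))\longrightarrow\int\chi\,d\nu_{\epsilon/2\mathcal Z}.$$
*The law $\nu_0$ is uniform on $[-1,1]$.*

### 6.3 Proof of Theorems 2.2 and 2.3

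We may assume that $\chi$ is non-negative and Lipschitz. Below, $o(1)$ refers to $L\to\infty$ followed by $k\downarrow0$.

By Lemma 3.2 and (3.4), the states contributing to $S^\epsilon_L(k;\chi)$ have $r=O(k)$ and $k_-=O(k^2)$. So Proposition 6.1 applies to them. Put $x=n_-/L$. Then $k_+=k+O(k^2)$, and the argument of $\chi$ is
$$X(Y^+)+8\pi m_*v_s\,x/k^2+o(1).$$
Write $L^{-z^2}s_Y(z)^2=b(|Y|,z)\,\mathsf M_z(Y)$, where for $n\ge1$
$$b(n,z)=L^{-z^2}\frac{(z^2)_n}{n!}=\frac{(n/L)^{z^2-1}}{L\,\Gamma(z^2)}\big(1+O(1/n)\big).$$

For large $L$ we have $z_\pm^2=\alpha_\pm(1+O(k))$. Here $\alpha_\pm=1/4\mathcal Z^2$ in regime (F), and $\alpha_\pm=(k\varrho(\pm q)/\mathcal Z)^2$ in regime (D). Since $n_\pm<L$, replacing the exponent $z_\pm^2$ by $\alpha_\pm(1\mp Ck)$ gives upper and lower bounds for $b$ that do not depend on $Y$.

We now sum over the diagrams of given sizes by Proposition 6.2. At fixed $k$, the terms with bounded $n_-$ vanish as $L\to\infty$, and the remaining sum over $n_-$ becomes an integral. Put $\bar\chi(y)=\int\chi(X+y)\,\nu_{\epsilon/2\mathcal Z}(dX)$. Then $S_L^\epsilon(k;\chi)$ lies between two expressions of the form
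$$(1+o(1))\,\frac{\mathcal A'\,(k/2\pi)^{\alpha_+-1}}{\Gamma(\alpha_+)}\int_0^{Ck^2}\Big(\bar\chi\big(8\pi m_*v_sx/k^2\big)+o(1)\Big)\frac{x^{\alpha_-(1\pm Ck)-1}}{\Gamma(\alpha_-)}\,dx .$$

In regime (F), rescaling $x$ and using $k^{Ck}\to1$ gives Theorem 2.3, with
$$C_\epsilon=A_\epsilon\,(2\pi)^{1-\alpha}(8\pi m_*v_s)^{-\alpha}\,\Gamma(\alpha)^{-2}.$$

In regime (D), $\alpha_\pm\asymp k^2$, and the prefactor is $(\mathcal Z^2k/2\pi)(1+o(1))$. The measure in $x$ has total mass $1+o(1)$, and it gives mass $o(1)$ to $[\delta k^2,Ck^2]$ for every $\delta>0$. So the integral tends to $\bar\chi(0)$, which proves Theorem 2.2. ∎

## Conclusion

At every repulsive coupling, the long-wavelength dynamics of the Lieb–Liniger gas on the time scale $\ell^2$ is that of free fermions. The interaction survives only through $v_s$, $m_*$, $\mathcal Z$ and the normalisation of the fields.

Two limitations remain. For more than two density operators we have not removed the condition $\log L=o(\ell)$: the sum over soft particle–hole pairs then has terms of both signs, and the method of Section 6 does not apply. Also, Theorems 2.2 and 2.3 give weak convergence of the line shapes, not pointwise convergence.

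## Appendix A. Monotonicity of the velocities

Let $I_1<\dots<I_M$ be real, and index the roots by $1,\dots,M$. Put $V_a=2L(\mathcal G^{-1}\mu)_a$. Differentiating (2.1) gives
$$\partial E/\partial I_a=2\pi V_a/L,\qquad V_a=-2L\,\partial_L\mu_a .$$

**Lemma A.1.** *The gaps $g_a=\mu_{a+1}-\mu_a$ satisfy*
$$g_a\ge\frac{2\pi(I_{a+1}-I_a)}{L+2M/c},\qquad V_{a+1}-V_a\ge\frac{2Lg_a}{L+2M/c}.$$

*Proof —* Subtracting consecutive Bethe equations gives
$$g_a=\frac{2\pi(I_{a+1}-I_a)}{L+S_a(g)},\qquad S_a(g)=\sum_b\int_0^1K(\mu_a-\mu_b+tg_a)\,dt\le\frac{2M}c .$$
This proves the first inequality. Conversely, a positive solution of this system gives a solution of (2.1) after a translation, so it is unique.

Each $|\mu_a-\mu_b+tg_a|$ is a non-decreasing function of all the gaps, and $K(u)$ decreases with $|u|$. Hence the right-hand side of the system is an order-preserving map of $g$.

Let $L'>L$, and iterate the map for $L'$ starting from $g(L)$. The iterates decrease to a positive fixed point, which must be $g(L')$. Comparing with the first iterate, $g_a(L')\le g_a(L)(L+S_a)/(L'+S_a)$. Letting $L'\downarrow L$ gives $-\partial_Lg_a\ge g_a/(L+2M/c)$. ∎

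*Proof of Lemma 3.2 —* In the ground state, $V_a=v(\mu_a)+O(1/L)$ by (3.3). So Lemma A.1 gives $v'\ge2/(1+2D/c)$ on $[-q,q]$.

For a general state, put $y_a=I_a-a$ and let $\bar y$ be the mean of the $y_a$. The real quantum numbers $a+\bar y$ describe a Galilean boost of the ground state, whose energy is at least $E_M$. Since $y_a$ is non-decreasing, the sequence $T_b=\sum_{a>b}(y_a-\bar y)$ is concave. It vanishes at $b=0$ and $b=M$, and its maximum is $\frac12\sum|y_a-\bar y|$.

Along the segment from $(a+\bar y)$ to $(I_a)$, Lemma A.1 gives $V_{b+1}-V_b\ge1/CL$. Integrating along this segment and summing by parts,
$$E-E_M\ge\frac{2\pi}L\int_0^1\sum_b(V_{b+1}-V_b)T_b\,ds\ge\frac1{CL^2}\sum_bT_b\ge\frac1{CL}\sum_a|y_a-\bar y| .$$
Finally, $M|\bar y|=L|P|/2\pi$. ∎

## Appendix B. A random growth of Young diagrams

Let $Y$ have $m$ boxes, and let $\square$ be an addable box of content $\gamma$. Put $\mathsf P_Y(\gamma)=\dim(Y\cup\square)/((m+1)\dim Y)$, where $\dim$ counts standard tableaux. Kerov's formula [19] reads
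$$R_Y(u):=\sum_\gamma\frac{\mathsf P_Y(\gamma)}{u-\gamma}=\frac1u\prod_{\square\in Y}\frac{(u-\gamma)^2}{(u-\gamma)^2-1}.\tag{B.1}$$
Thus $\mathsf P_Y$ is a probability with mean $0$ and variance $m$. It follows that
$$w_z(Y,\gamma)=\mathsf P_Y(\gamma)\frac{(z+\gamma)^2}{z^2+m}$$
is a probability too. By the hook formula, the product of the $w_z$ along any growth path from one box to $Y$ is $\mathsf M_z(Y)/\dim Y$.

Define the *profile* of $Y$ on the circle $|\zeta|=2$ by $\Phi(\zeta)=\sum_{\square}(m\zeta-\gamma)^{-1}$. Let $\|\cdot\|$ be the $L^2$ norm on this circle, and let $d(Y)$ be the number of diagonal hooks of $Y$.

**Lemma B.1.** *Let $Y_m$ grow from one box with the probabilities $w_z$, where at each step $z\in[-1,1]$ may depend on the past. Then, for $m\le n$,*
$$\mathbb E\,e^{m\|\Phi_n-\Phi_m\|^2/C}\le C,\qquad\mathbb E\,e^{d(Y_m)}\le Cm^2,\qquad\mathbb E\,e^{\mathcal H(Y_n)/4}\le C.$$

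*Proof — The profile.* Put $u=m\zeta$ and $\Sigma=\sum_{\square\in Y_m}(u-\gamma)^{-2}=O(1/m)$. If the next box has content $\gamma$, then
$$\Phi_{m+1}(\zeta)-\Phi_m(\zeta)=(u-\gamma)^{-1}-\zeta\Sigma+O(m^{-2}).$$
By (B.1), $uR_{Y_m}(u)=1+\Sigma+O(m^{-2})$. So the conditional mean of $(u-\gamma)^{-1}$ is
$$\frac{(z+u)^2R_{Y_m}(u)-u-2z}{z^2+m}=\zeta\Sigma+O(m^{-2}).$$
The increments of $\Phi_m(\zeta)$ are therefore $O(1/m)$, with conditional mean $O(m^{-2})$. Azuma's inequality gives the first bound at each $\zeta$, and Jensen's inequality gives it for the norm.

*The hooks.* Let $Y^{(i)}$ be $Y$ with its first $i$ diagonal hooks removed. A hook with arm $a$ and leg $b$ contributes the factor
$$\frac{(a-u)(b+u)}{(a+1-u)(b+1+u)}$$
to (B.1). This factor lies in $[0,1]$ when $u$ is the content of a box addable to a later hook. So $\mathsf P_Y\le\mathsf P_{Y^{(i)}}$ for boxes outside the first $i$ hooks. The probability of adding such a box is at most
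$$\frac{z^2+|Y_m^{(i)}|}{z^2+m}\le\frac{1+|Y_m^{(i)}|}{1+m}.$$

Taking $i=d(Y_m)$ shows that a new hook starts with probability at most $1/(1+m)$. This gives the second bound.

For fixed $i\ge1$, the sequence $(1+|Y^{(i)}_m|)/(1+m)$ is a supermartingale, and $Y_m^{(i)}$ is empty for $m\le i^2$. Hence the length $x_i$ of the $i$-th hook of $Y_n$ satisfies $\mathbb E\,x_i\le Cn/i^2$. By convexity,
$$e^{\mathcal H/4}\le\frac1n\sum_\square\Big(\frac n{1+|\gamma|}\Big)^{1/4}\le C\sum_i(x_i/n)^{3/4}.$$
The expectation of the right-hand side is at most $C\sum_ii^{-3/2}$. ∎

We have $X(Y)=\frac1{\pi i}\oint\zeta\,\Phi(\zeta)\,d\zeta$. So Lemma B.1 gives
$$\mathbb E\,|X(Y_n)-X(Y_m)|^2\le C/m.\tag{B.2}$$
For constant $z$, this proves the existence of $\nu_z$. At $z=0$, the measure $\mathsf M_z$ extends continuously to the uniform law on hooks. On a hook, $X=(a-b)/n$, so $\nu_0$ is uniform on $[-1,1]$.

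*Proof of Proposition 6.2 —* Cauchy's formula turns each inner sum in (6.1) into
$$\frac1L\sum_\square U(\gamma/L)=\frac nL\oint U(n\zeta/L)\,\Phi(\zeta)\frac{d\zeta}{2\pi i}.$$
With $n_\pm$ fixed, this defines $z_\pm$ for any pair $\Phi=(\Phi^+,\Phi^-)$ of profiles. An empty $Y^-$ is simply omitted. Every profile has integral $2\pi i$, so the constant term of $U$ contributes the same amount for all of them. Therefore
$$|z_\pm(\Phi)-z_\pm(\Phi')|\le Cr^2\|\Phi-\Phi'\|.$$
Since $\operatorname{dist}(z_\pm,\mathbb Z)\ge\vartheta/C$ and $r\le C\vartheta$, at a step from $m$ to $m+1$ boxes we have
$$\Big|\log\frac{w_{z_\pm(\Phi)}}{w_{z_\pm(\Phi')}}\Big|\le Cr\|\Phi-\Phi'\|\Big(\frac1{1+|\gamma|}+\frac1m\Big).\tag{B.3}$$

Now grow the two diagrams simultaneously, stopping each at its size $n_\pm$. For $2^j\le m<2^{j+1}$, use the parameters $z_\pm$ computed from the profiles at time $2^j$. This defines a probability on pairs of growth paths. The sum in the proposition is exactly
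$$\mathbb E\big[e^{\beta+\mathcal R}\chi(X(Y^+))\big],$$
where $e^{\mathcal R}$ is the product, over all steps, of $w_z$ at the final parameter divided by $w_z$ at the parameter used.

Let $\delta_j$ be the distance between the final profiles and those at time $2^j$. Let $d_j$ be the total number of hooks at time $2^{j+1}$. Each content occurs at most $d_j$ times, so (B.3) gives
$$|\mathcal R|\le Cr\sum_j(j+1)\,\delta_jd_j .$$
Since $d_j\le C2^{j/2}$,
$$(j+1)\delta_jd_j\le2^{3j/4}\delta_j^2+(j+1)^22^{-3j/4}d_j^2\le C(j+1)^32^{-j/4}\Big(2^j\delta_j^2+\frac{d_j}{j+1}\Big).$$
By Lemma B.1, the variables in the last bracket have an exponential moment bounded uniformly in $j$. Their coefficients are summable. By convexity, $(|\mathcal R|+|\beta|)/r$ has an exponential moment bounded uniformly in $n_\pm$ and $L$. Hence $\mathbb E|e^{\beta+\mathcal R}-1|=O(r)$.

It remains to find the limit of $\mathbb E\,\chi(X(Y^+))$. All the parameters used for $Y^+$ tend to $\epsilon/2\mathcal Z$. So, for fixed $m$, the law of $Y_m^+$ tends to $\mathsf M_{\epsilon/2\mathcal Z}$. We conclude by (B.2), letting $m\to\infty$. ∎
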